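\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tL}{\widetilde{\mathcal{L}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Strict inequalities for loops, interlacements and the GFF]{Strict inequalities for loop clusters, random interlacements and the free field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 60G15, 60G60, 60J25}
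\keywords{Gaussian free field, loop soup, metric graph, percolation by loops, random interlacements}

\begin{abstract}
Lupu's couplings with the Gaussian free field give two inequalities between critical parameters: $\alpha_c\geq\frac12$ for percolation by random walk loops, and $h_*\leq\sqrt{2u_*}$ for the level sets of the free field and the vacant set of random interlacements. We prove that both are strict on $\ZZ^d$ for every $d\geq3$. More precisely, on every transient vertex-transitive graph there is $\varepsilon>0$ such that two sets are no more likely to be connected by the loop soup of parameter $\frac12+\varepsilon$ than by a sign cluster of the metric graph free field. It follows that the critical intensity of the Brownian loop soup in $\RR^3$ is also strictly larger than $\frac12$. On the same class of graphs we show that $u_*>0$, and that $h_*<\sqrt{2u_*}$ whenever $h_*$ is finite.
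\end{abstract}

\maketitle

\section{Introduction}

We begin with the setting. The three theorems are then stated in turn, each with the earlier work on it and the place where it is proved.

Throughout, $\cG=(V,E)$ is a connected, transient, vertex-transitive graph of finite degree $\Delta$, with unit conductances and no killing. The main example is $\ZZ^d$, $d\geq3$. Let $(X_n)_{n\geq0}$ be the simple random walk on $\cG$ and $p_n(x,y)$ its transition probabilities. The Gaussian free field $(\phi_x)_{x\in V}$ is the centred Gaussian field with covariance
\[
G(x,y)=\frac1\Delta\sum_{n\geq0}p_n(x,y).
\]
The loop measure $\mu$ gives mass $\Delta^{-j}/j$ to each rooted nearest-neighbour loop of length $j\geq2$. The loop soup $\cL_\alpha$ is the Poisson point process of intensity $\alpha\mu$ (\cite{LeJan}); holding times play no role here. Two sets of vertices are connected, written $S\lr T$, if they intersect or are joined by a finite chain of loops in which consecutive loops share a vertex. Let $\alpha_c$ be the infimum of the $\alpha$ for which $\cL_\alpha$ has an infinite cluster with positive probability.

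The metric graph $\widetilde\cG$ is obtained by turning each edge into an interval of length $\frac12$. It carries a Brownian loop soup $\tL$ of parameter $\frac12$, whose trace on $V$ is $\cL_{1/2}$, and a continuous extension of $\phi$. Lupu \cite{Lupu} proved that the two can be coupled so that the clusters of $\tL$ are the sign clusters of $\phi$. Consequently the connection probabilities of $\cL_{1/2}$ are bounded by those of the sign clusters. Our main result is that this bound survives an increase of the intensity. For $\Lambda\subseteq V$, let $\widetilde\Lambda$ be the union of $\Lambda$ and of the open edges with an endpoint in $\Lambda$. Let $\cL_\alpha^\Lambda$ and $\tL^\Lambda$ consist of the loops contained in $\Lambda$ and in $\widetilde\Lambda$ respectively.

\begin{thm}\label{ThmCompare}
There is $\varepsilon=\varepsilon(\cG)>0$ such that for all $\Lambda\subseteq V$ and all $S,T\subseteq\Lambda$,
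\[
\PP\big(S\lr T\text{ in }\cL^\Lambda_{1/2+\varepsilon}\big)\leq\PP\big(S\lr T\text{ in }\tL^\Lambda\big).
\]
In particular, $\PP(x\lr y\text{ in }\cL_{1/2+\varepsilon})\leq\frac2\pi\arcsin\big(G(x,y)/G(x,x)\big)$.
\end{thm}

This is a comparison of connection probabilities; we do not claim a stochastic domination of the clusters. The proof occupies Sections \ref{SecMetric}--\ref{SecTrade}. We explore the discrete cluster of $S$. On each edge of its boundary, the metric graph offers an additional chance of connection. We give up these chances a little at a time, and each portion pays for the additional loops of one dyadic length. On $\ZZ^3$ the loops of length about $n$ cost $C\varepsilon n^{-1/4}$ per boundary edge, whatever the shape of the explored set, and these costs are summable.

In Section \ref{SecPerco} we turn to percolation. Lupu \cite{Lupu} showed that $\alpha_c\geq\frac12$ on $\ZZ^d$, and Chang, Du and Li \cite{CDL} showed that $\frac12$ is exactly the threshold on the metric graph. Strict inequality is not automatic: on the killed half-plane $\alpha_c=\frac12$ (\cite{LupuHalf}). For large $d$ it follows from the asymptotics of Chang and Sapozhnikov \cite{CS}. Betz, Drewitz, Klippel and M\"onch \cite{BDKM} recently proved it on regular trees and on $\ZZ^d$, $d\geq5$. On $\ZZ^d$ they bound the mean number of vertices sharing a loop with the origin, which is infinite for $d=3,4$. These two dimensions are left open in \cite{BDKM} and \cite{Gao}.

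The same question arises for the Brownian loop soup in $\RR^3$, whose phase transition is studied in \cite{JL} and \cite{Gao}. Its critical intensity is at least $\frac12$ by the work of Cai and Ding \cite{CDgap}, who asked whether equality holds. We answer both questions.

\begin{thm}\label{ThmPerco}
Let $\varepsilon$ be as in Theorem \ref{ThmCompare}.
\begin{itemize}
\item Almost surely all clusters of $\cL_{1/2+\varepsilon}$ are finite. Thus $\alpha_c>\frac12$ on every transient vertex-transitive graph, in particular on $\ZZ^3$ and $\ZZ^4$.
\item Almost surely all clusters of the Brownian loop soup in $\RR^3$ of intensity $\frac12+\varepsilon(\ZZ^3)$ are bounded.
\end{itemize}
\end{thm}

Section \ref{SecLevel} concerns Sznitman's random interlacements (\cite{Sz10}, and \cite{Tei} for general graphs). The vacant set $\mathcal V^u$ at level $u$ satisfies $\PP(K\subseteq\mathcal V^u)=e^{-u\operatorname{cap}(K)}$ for finite $K$, the capacity being normalized by $\operatorname{cap}(\{x\})=1/G(x,x)$. Let $u_*$ be the supremum of the $u\geq0$ for which $\mathcal V^u$ percolates, and $h_*$ the supremum of the $h$ for which $\{x\in V:\phi_x>h\}$ percolates. On $\ZZ^d$ both are finite (\cite{Sz10}, \cite{RS}), and Lupu \cite{Lupu} proved that $h_*\leq\sqrt{2u_*}$.

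To our knowledge, strict inequality has been established only on trees, by Sznitman \cite{Sz16} and by Ab\"acherli and Sznitman \cite{AS}; see the discussion in \cite{Sz19}. Positivity of $u_*$ is known on $\ZZ^d$ (\cite{Sz10}, \cite{SidSz}) and under various geometric assumptions (\cite{Tei}, \cite{DPRgeo}). Fix a vertex $o$.

\begin{thm}\label{ThmLevel}
For every $H>0$ there is $c=c(\cG,H)>0$ such that for all $h\in(0,H]$,
\[
\PP\big(o\lr\infty\text{ in }\{x\in V:\phi_x>h-c\}\big)\leq\PP\big(o\lr\infty\text{ in }\mathcal V^{h^2/2}\big).
\]
Consequently $u_*>0$, and $h_*<\sqrt{2u_*}$ whenever $h_*<\infty$. In particular $h_*<\sqrt{2u_*}$ on $\ZZ^d$ for all $d\geq3$.
\end{thm}

The proof, which is independent of the preceding sections, follows the enhancement scheme of Aizenman and Grimmett \cite{AG}. The new ingredient is a uniform bound on the field next to a pivotal vertex.

\section{Metric graph clusters seen by the random walk}\label{SecMetric}

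Until Section \ref{SecPerco}, the constants $c,C>0$ depend only on $\cG$. A path $\sigma=(\sigma_0,\dots,\sigma_{|\sigma|})$ has weight $w(\sigma)=\Delta^{-|\sigma|}$, which is invariant under reversal. We often identify a path with its set of vertices. We write $B(x,r)$ for closed balls and $\tau_U$ for the exit time of $X$ from $U$. For a measure $\nu$ we write $\nu(f)=\sum_y\nu(y)f(y)$ and $|\nu|=\nu(1)$.

By the structure theory of transitive graphs and the associated heat kernel bounds (\cite{Woess}, Sections 5 and 14), one of the following holds.
\begin{itemize}
\item[(a)] Balls have volume of order $r^d$ with $d\in\{3,4,5\}$, and the walk satisfies two-sided Gaussian bounds. We then set $\beta=(d-2)/4$.
\item[(b)] $\sup_{x,y}p_n(x,y)\leq Cn^{-3}$. We then set $\beta=1$.
\end{itemize}
In both cases
\begin{equation}\label{EqHK}
\sum_{j\geq n}\sup_{x,y}p_j(x,y)\leq Cn^{-2\beta}.
\end{equation}
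In case (a) we also use two consequences of the Gaussian bounds, valid for all integers $\ell\geq1$.
\begin{itemize}
\item[(a1)] If $\dist(x,y)\leq2\ell$, then $\sum_{n\leq4\ell^2}p_n(x,y)\geq c\ell^{2-d}$.
\item[(a2)] The maximal number of non-overlapping subintervals of $[0,4\ell^2]$, over each of which $X$ moves by at least $\ell$, has mean at most $C$.
\end{itemize}

A \emph{domain} is a bounded open subset $O$ of $\widetilde\cG$ with finite boundary. Let $G_O$ be the Green's function of the Brownian motion killed on leaving $O$. It is bounded by $C$. Consider the loops of $\tL$ contained in $O$, and for finite $T\subseteq O$ let $\cC(T)$ be the union of their clusters that meet $T$. We use the following facts from \cite{Lupu} (Proposition 2.1, Section 3 and Proposition 5.2).
\begin{itemize}
\item The clusters are the sign clusters of a free field $\phi$ with covariance $G_O$.
\item (Markov property.) Given $\cC(T)$ and the field on it, the field on the domain $O\setminus\overline{\cC(T)}$ is a free field with zero boundary values. So the other clusters are distributed as those of the loop soup in that domain.
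\item For $y,z\in O$,
\begin{equation}\label{EqArcsin}
\PP(y\lr z)=\frac2\pi\arcsin\frac{G_O(y,z)}{\sqrt{G_O(y,y)G_O(z,z)}}.
\end{equation}
\end{itemize}

The star $\st(y)$ of a vertex $y$ is the union of $y$ and the $\Delta$ open edges at $y$. For a set of vertices $\sigma$, let $\st(\sigma)=\bigcup_{y\in\sigma}\st(y)$. Call a vertex $y$ \emph{free} in $O$ if $\st(y)\subseteq O$, and call a path free if all its vertices are. The next lemma is a variant of the computations of effective conductances and capacities of clusters in \cite{LW}, \cite{DW} and \cite{DPR}.

\begin{lemma}\label{LemBasic}
Let $O$ be a domain, $T\subseteq O$ finite, $W=\cC(T)$ and $\chi(y)=\PP(y\in W)$. For non-negative measures $\nu,\nu'$ on the free vertices, set
\[
R(\nu,\nu')=\sum_{\sigma\text{ free},\ \sigma\cap W\neq\emptyset}\nu(\sigma_0)\,w(\sigma)\,\nu'(\sigma_{|\sigma|}).
\]
Then for all $q\geq0$,
\[
\EE\big[R(\nu,\nu')\wedge q\big]\leq C\sqrt{q\,\nu(\chi)\,\nu'(\chi)}.
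\]
\end{lemma}

\begin{proof}
Let $Q=G_O-G_{O\setminus\overline W}$, extended bilinearly to measures. Then $Q(y,y')$ is the mean local time at $y'$ that the Brownian motion from $y$ accumulates after hitting $\overline W$ and before leaving $O$. At a free vertex this motion accumulates a mean local time $1/\Delta$ and then reaches a uniformly chosen neighbour. Hence $Q\geq0$ and $R\leq\Delta Q$. We claim that
\begin{equation}\label{EqQ}
\EE[Q(\nu,\nu)\wedge q]\leq C\sqrt q\,\nu(\chi).
\end{equation}

Suppose first that $T=\{z\}$, and let $\lambda>0$. The Cameron--Martin formula and the Markov property give
\begin{align*}
\PP\big(\phi_z>\lambda G_O(z,\nu)\big)
&=\EE\Big[1_{\phi_z>0}\,e^{-\lambda\nu(\phi)-\lambda^2G_O(\nu,\nu)/2}\Big]\\
&=\EE\Big[1_{\phi_z>0}\,e^{-\lambda\nu(\phi1_W)-\lambda^2Q(\nu,\nu)/2}\Big]
\leq\frac12\EE\Big[e^{-\lambda^2Q(\nu,\nu)/2}\Big].
\end{align*}
Therefore, by \eqref{EqArcsin},
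\[
\EE\Big[1-e^{-\lambda^2Q(\nu,\nu)/2}\Big]\leq\PP\big(|\phi_z|\leq\lambda G_O(z,\nu)\big)\leq\frac{\lambda G_O(z,\nu)}{\sqrt{G_O(z,z)}}\leq C\lambda\nu(\chi).
\]
Taking $\lambda^2=2/q$ proves \eqref{EqQ} in this case.

For general $T$, reveal the clusters of its points one after another, and apply the previous case in the domain that remains at each step. Both $Q(\nu,\nu)$ and $\nu(W)$ are the sums of the contributions of these steps. Since $r\mapsto r\wedge q$ is subadditive, \eqref{EqQ} follows.

Finally, $2Q(\nu,\nu')\leq Q(t\nu+\nu'/t,\,t\nu+\nu'/t)$ for $t>0$. Apply \eqref{EqQ} to $t\nu+\nu'/t$ and optimize over $t$.
\end{proof}

\section{Connections between a path and the boundary}\label{SecPath}

Let $U\subseteq V$ be finite, and let $\partial U$ be the set of edges with exactly one endpoint in $U$. For $e\in\partial U$, denote this endpoint by $e^+$, the other one by $e^-$, and the midpoint by $m_e$. For $\sigma\subseteq U$ define the deterministic quantity
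\[
Z(\sigma)=\sum_{e\in\partial U}\PP\big(m_e\lr\st(\sigma)\text{ in }\tL^U\big).
\]
It is non-decreasing and subadditive in $\sigma$. In this section we show that it is at most of order $n^\beta$ on a random walk path of length $n$, uniformly in $U$.

\begin{lemma}\label{LemMean}
For all finite $U$, all $x\in U$ and $n\geq1$, $\EE_x\big[Z(X[0,n\wedge\tau_U))\big]\leq Cn^\beta$.
\end{lemma}

\begin{proof}
Let $W_e$ be the set of vertices in the cluster of $m_e$, and $\chi_e(y)=\PP(y\in W_e)$. For $y\in U$ we have $G_{\widetilde U}(y,m_e)=\frac12G_{\widetilde U}(y,e^+)$, and $G_{\widetilde U}(y,e^+)$ is the probability that the walk from $y$ leaves $U$ through $e$. The variances at $y$ and $m_e$ are at least $1/\Delta$ and $1/4$. So \eqref{EqArcsin} gives
\begin{equation}\label{EqSumChi}
\sum_{e\in\partial U}\chi_e(y)\leq C,\qquad y\in U.
\end{equation}
If $m_e\lr\st(y)$, then $y=e^+$ or $\dist(y,W_e)\leq1$. Hence $Z(\{y\})\leq C$, which settles case (b).

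Consider case (a), and let $L=\lceil\sqrt n\rceil$. By subadditivity, the strong Markov property and (a2), it is enough to bound by $CL^{(d-2)/2}$ the mean of $Z$ on the path stopped just before it leaves $U\cap B(x,L)$. The mean number of $e\in\partial U$ such that this path visits $e^+$ is at most $\Delta$. From a neighbour of $W_e$, the walk steps into $W_e$ with probability at least $1/\Delta$. Thus, with $U'=U\cap B(x,L+1)$ and $\tau=\tau_{U'}$, it remains to prove that
\begin{equation}\label{EqHit}
\sum_{e\in\partial U}\EE\big[\PP_x(X\text{ hits }W_e\text{ before }\tau)\big]\leq CL^{(d-2)/2}.
\end{equation}

Let $t$ be the hitting time of $W_e$. We split the event $\{t<\tau\}$ according to the exit point $v=X_\tau$ and to the power of two $\ell\leq2L+3$ such that
\[
\ell\leq\max_{t\leq s\leq\tau}\dist(X_s,v)<2\ell.
\]
Fix $\ell$. For $v\notin U'$ put $q_v=\PP_x(X_\tau=v)$, and define two measures on $U'$.
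\begin{itemize}
\item $\nu_v(y)$ is the probability that the walk from $x$ first visits $B(v,2\ell)$ at $y$, before time $\tau$.
\item $\nu'_v(y)$ is the probability that the walk from $v$ first reaches distance $\ell$ from $v$ at $y$, and stays in $U'$ from time $1$ until then.
\end{itemize}
Cut the trajectory at its first visit to $B(v,2\ell)$ and at the last time before $\tau$ at which it is at distance $\ell$ from $v$. The middle piece meets $W_e$, and the reversal of the last piece is counted by $\nu'_v$. So the part of the event indexed by $(\ell,v)$ has probability at most $R(\nu_v,\nu'_v)\wedge q_v$, where $R$ is taken with $O=\widetilde U$ and $T=\{m_e\}$.

By Lemma \ref{LemBasic}, \eqref{EqSumChi} and two applications of the Cauchy--Schwarz inequality, the contribution of $\ell$ to \eqref{EqHit} is at most
\[
C\sum_v\sum_e\sqrt{q_v\,\nu_v(\chi_e)\,\nu'_v(\chi_e)}
\leq C\sum_v\sqrt{q_v|\nu_v||\nu'_v|}
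\leq C\Big(\sum_v|\nu_v||\nu'_v|\Big)^{1/2}.
\]
To bound the last sum, let the walk continue after $\tau$. By (a1),
\[
c\ell^{2-d}|\nu_v|\leq\EE_x\big[\#\{s\leq\tau+4\ell^2:X_s=v\}\big].
\]
Multiply by $|\nu'_v|$, sum over $v\notin U'$ and use the Markov property at time $s$. The right-hand side becomes the mean number of $s\in[\tau,\tau+4\ell^2]$ such that $X_s\notin U'$ and the walk then stays in $U'$ until it is at distance $\ell$ from $X_s$. These displacements take place on disjoint time intervals, so by (a2) their mean number is at most $C$. Hence $\sum_v|\nu_v||\nu'_v|\leq C\ell^{d-2}$. Summing over $\ell$ gives \eqref{EqHit}.
\end{proof}

For a path $\omega$ in $\cG$, let $Z^*(\omega)$ be the maximum of $Z(\sigma)$ over the subpaths $\sigma$ of $\omega$ that are contained in $U$, or $0$ if there are none.

\begin{lemma}\label{LemExp}
There is $\eta_0>0$ such that for all finite $U$, all $x\in V$ and all powers of two $n$,
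\[
\EE_x\Big[\exp\big(16\eta_0n^{-\beta}Z^*(X[0,2n])\big)\Big]\leq C.
\]
\end{lemma}

\begin{proof}
We start with Khas'minskii's argument. Let $a_j$ be $3$ times the bound of Lemma \ref{LemMean} for time $j$. With probability at least $2/3$, the quantity $Z(X[0,s])$ does not exceed $a_j$ for any $s<j\wedge\tau_U$. Restarting at the first time at which it does, and using subadditivity, we get by induction
\[
\sup_x\PP_x\big(Z(X[0,j\wedge\tau_U))>ka_j\big)\leq3^{-k},\qquad k=0,1,2,\dots
\]
The integer interval $[0,4n)$ contains $2^l$ dyadic intervals of length $j_l=2^{-l}4n$. Outside an event of probability $\sum_l2^l3^{-(k+l)}\leq3^{1-k}$, for every $l$, each of these intervals $I$ with $X(I)\subseteq U$ satisfies $Z(X(I))\leq(k+l)a_{j_l}$. Any subinterval of $[0,4n)$ is a union of dyadic intervals, at most two of each length. So outside the same event,
\[
Z^*(X[0,2n])\leq2\sum_l(k+l)a_{j_l}\leq C(k+1)n^\beta.\qedhere
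\]
\end{proof}

\section{Trading boundary marks for loops}\label{SecTrade}

For a vertex $x$ and an edge $e$ at $x$, call a loop of $\tL$ an \emph{$(x,e)$-loop} if it visits $x$ and the midpoint of $e$, but no other vertex or midpoint. These classes of loops are disjoint and have the same positive intensity. Similar classes are used in \cite{BDKM} to find a Bernoulli percolation inside $\tL$. We fix $\eta\in(0,\eta_0]$ so small that each class is non-empty with probability at least $1-e^{-\eta}$.

Given rates $(\delta_e)_{e\in\partial U}$, a set of \emph{marks} is a random set $Y$ that contains each $m_e$ with probability $1-e^{-\delta_e}$, independently of the other midpoints and of the loops. The following estimate compares the effect of additional loops with that of additional marks.

\begin{proposition}\label{PropKey}
Let $U$ and $A$ be disjoint finite sets of vertices, $T\subseteq U$, and $W=\cC(T)$ in $\tL^U$. Let $n\geq2$ be a power of two, and $\delta_e\in[0,\eta n^{-\beta}]$ for $e\in\partial U$. Set
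\begin{align*}
F&=\exp\Big(-\sum_{e\in\partial U}\delta_e1_{m_e\in W}\Big),\\
N&=\#\{e\in\partial U:e^-\in A,\ m_e\in W\},\\
M&=\mu\big(\gamma\subseteq U\cup A:\ n\leq|\gamma|<2n,\ \gamma\text{ visits }A\text{ and }W\big).
\end{align*}
Then $\EE[FM]\leq C_1n^{-\beta}\EE[FN]$, where $C_1$ depends only on $\cG$.
\end{proposition}

\begin{proof}
Write $\zeta=\eta n^{-\beta}Z$ and $\zeta^*=\eta n^{-\beta}Z^*$. In this proof, a discrete loop is understood to lie in $U\cup A$, to visit $A$, and to have length in $[n,2n)$. A \emph{segment} of such a loop is a maximal run of cyclically consecutive vertices in $U$. It is preceded and followed by vertices of $A$.

\emph{Step 1: removing the clusters of the marks.} Let $Y$ be a set of marks with rates $(\delta_e)$. Let $O=\widetilde U\setminus\overline{\cC(Y)}$ and
\[
D=\{Y\cap W=\emptyset\}=\{T\cap\cC(Y)=\emptyset\}.
\]
The word ``free'' refers to $O$. We have $\PP(D\mid\tL^U)=F$, and for a fixed path $\sigma$ in $U$,
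\[
\PP\big(D,\ \sigma\text{ free}\mid\tL^U\big)=F\exp\Big(-\sum_e\delta_e1_{m_e\notin W,\ m_e\lr\st(\sigma)}\Big).
\]
Given $W$, the other clusters are those of a loop soup in a subdomain of $\widetilde U$. So the last sum has conditional mean at most $\zeta(\sigma)$, and Jensen's inequality gives
\[
\PP(D,\ \sigma\text{ free}\mid W)\geq Fe^{-\zeta(\sigma)}.
\]
For each loop counted in $M$, apply this to one of its segments that meets $W$, chosen as a function of $W$. We obtain
\begin{equation}\label{EqStep1}
\EE[FM]\leq\sum_{k\geq0}e^{k+1}\EE[1_DM_k],
\end{equation}
where $M_k$ is the $\mu$-mass of the loops having a free segment $\sigma$ that meets $W$ and satisfies $\zeta(\sigma)\geq k$.

From now on we condition on $Y$ and $\cC(Y)$, on the event $D$, and write $\PP',\EE'$ for the conditional law. Under it, $W$ is the union of the clusters of $T$ for the loop soup in $O$. Let $\chi(y)=\PP'(y\in W)$ if $y$ is free, and $\chi(y)=0$ otherwise. Put
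\[
\Sigma=\sum_{e\in\partial U,\ e^-\in A}\chi(e^+).
\]
If $e^+$ is free, the loops in $\st(e^+)$ connect it to $m_e$ with probability $c>0$. By the FKG inequality for Poisson processes, $\EE'[N]\geq c\Sigma$. Since $\EE[1_DN]=\EE[FN]$, the proposition will follow from \eqref{EqStep1} and the bound
\begin{equation}\label{EqGoal}
\EE'[M_k]\leq Cn^{-\beta}e^{-2k}\Sigma.
\end{equation}

For $z\in V$ and $t\geq0$, define a measure on the free vertices by
\[
\nu_{z,t}(y)=\PP_z(X_t\in A,\ X_{t+1}=y).
\]
By the symmetry of $p_t$,
\begin{equation}\label{EqSumNu}
\sum_z\nu_{z,t}(\chi)=\Sigma/\Delta.
\end{equation}
Call a segment of $\gamma$ \emph{short} if at least $|\gamma|/64$ of the $|\gamma|$ cyclic positions lie outside it, and \emph{long} otherwise. According to the type of the segment $\sigma$ in the definition of $M_k$, we have $M_k\leq M_k^{\rm short}+M_k^{\rm long}$.

\emph{Step 2: short segments.} The measure $\mu$ is invariant under change of root. At the price of a factor $64$ we may therefore require the root to lie outside $\sigma$. Thus $M_k^{\rm short}\leq\frac{64}n\sum_zI_z$, where $I_z$ is the total weight $w$ of such loops rooted at $z$. We bound $I_z$ in two ways.

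First, cutting the loop at the two ends of $\sigma$ gives $I_z\leq R(\nu_z,\nu_z)$, where $\nu_z=\sum_{t<2n}\nu_{z,t}$.

Second, consider such a loop of length $j$. By subadditivity, the first $\lfloor j/2\rfloor$ steps of either the loop or its reversal have $\zeta^*\geq k/2$. By Lemma \ref{LemExp} and \eqref{EqHK},
\[
I_z\leq2\,\PP_z\big(\zeta^*(X[0,n])\geq k/2\big)\sum_{j\geq n}\sup_{x,y}p_{\lceil j/2\rceil}(x,y)\leq Cn^{-2\beta}e^{-4k}.
\]
Lemma \ref{LemBasic} and \eqref{EqSumNu} now give
\[
\EE'[M_k^{\rm short}]\leq\frac Cn\,n^{-\beta}e^{-2k}\sum_z\nu_z(\chi)\leq Cn^{-\beta}e^{-2k}\Sigma.
\]

\emph{Step 3: long segments.} These exist only if $n\geq64$. A loop has at most one long segment $\sigma$, and then $n/2\leq|\sigma|<2n$. The vertices outside $\sigma$ form a path from $A$ to $A$ of some length $r\in[0,n)$. Put $t=\lfloor r/2\rfloor$ and $t'=\lceil r/2\rceil$, and root the loop $t$ steps before the end of this path. This gives
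\[
M_k^{\rm long}\leq\sum_{r<n}\sum_zR(\nu_{z,t},\nu_{z,t'})\wedge q_{z,r},
\]
where $q_{z,r}$ is the sum of $\nu_{z,t}(\sigma_0)w(\sigma)\nu_{z,t'}(\sigma_{|\sigma|})$ over all paths $\sigma$ in $U$ with $n/2\leq|\sigma|<2n$ and $\zeta(\sigma)\geq k$. Note that $q_{z,r}$ does not depend on $W$.

Cut such a path into four consecutive pieces $\sigma^1,\dots,\sigma^4$. The first and the last have $n/8$ steps. The other two have lengths differing by at most one, hence between $n/8$ and $n$. One of the four pieces has $\zeta\geq k/4$, so
\[
1\leq e^{-4k}\,e^{16\zeta(\sigma^1)}\big(e^{16\zeta(\sigma^2)}+e^{16\zeta(\sigma^3)}\big)e^{16\zeta(\sigma^4)}.
\]
Fix $\sigma^1$ and $\sigma^4$, and sum over the two middle pieces. Use Lemma \ref{LemExp} for the piece that carries the exponential, and \eqref{EqHK} for the other one and the sum over lengths. With
\[
f(y)=\EE_y\big[e^{16\zeta(X[0,n/8])};\ X[0,n/8]\subseteq U\big],
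\]
we get $q_{z,r}\leq Cn^{-2\beta}e^{-4k}\nu_{z,t}(f)\nu_{z,t'}(f)$. Lemma \ref{LemBasic} and the inequality $\sqrt{ab}\leq a+b$ then yield
\begin{align*}
\EE'[M_k^{\rm long}]
&\leq Cn^{-\beta}e^{-2k}\sum_{r<n}\sum_z\big(\nu_{z,t}(\chi)\nu_{z,t'}(f)+\nu_{z,t'}(\chi)\nu_{z,t}(f)\big)\\
&\leq Cn^{-\beta}e^{-2k}\sum_{e\in\partial U,\ e^-\in A}\chi(e^+)\sum_{r<n}\EE_{e^-}\big[1_{X_r\in A}f(X_{r+1})\big].
\end{align*}
The second line uses the symmetry of $p_t$ and $t+t'=r$. There are at most $8$ times $r<n$ such that $X_r\in A$ and $X[r+1,r+1+n/8]\subseteq U$. So the inner sum is at most $8\,\EE_{e^-}[e^{16\zeta^*(X[0,2n])}]\leq C$. This proves \eqref{EqGoal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCompare}]
Set
\[
\delta_i=\eta2^{-i\beta}\quad(i\geq1),\qquad\varepsilon=\eta(1-2^{-\beta})/C_1.
\]
We may assume that $\Lambda$ is finite, since a connection uses finitely many loops. Write $\cL^\Lambda_{1/2+\varepsilon}=\cL\cup\cL'$, where $\cL$ is the trace of $\tL^\Lambda$ and $\cL'$ is an independent soup of parameter $\varepsilon$. A loop has \emph{class} $i$ if its length is in $[2^i,2^{i+1})$. It is enough to prove the inequality when $\cL'$ is restricted to the classes $1,\dots,J-1$, for an arbitrary $J$.

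\emph{States.} A state is a pair $(K,\iota)$ with $K\subseteq\Lambda\setminus T$ and $\iota:K\to\{1,\dots,J\}$. Put $U=\Lambda\setminus K$. The \emph{available} loops are the loops of $\cL$ contained in $U$ and, for each $i$, the loops of $\cL'$ of class $i$ that avoid $\{x\in K:\iota(x)>i\}$. Let $P(K,\iota)$ be the probability that the available loops connect $K$ to $T$.

Let $Y_\iota$ be a set of marks on $\partial U$ with rate $\delta_{\iota(e^-)}$ if $e^-\in K$, and rate $0$ otherwise. Define
\[
\Phi(K,\iota)=\PP\big(Y_\iota\lr T\text{ in }\tL^U\big).
\]
We will show that $P\leq\Phi$.

\emph{Closing a set under $\cL$.} Given a state $(K,\iota)$ and $B_0\subseteq U$, let $B\supseteq B_0$ be the set of vertices connected to $B_0$ by the loops of $\cL$ in $U$. If $B\cap T=\emptyset$, extend $\iota$ to $K\cup B$ by the value $1$ on $B$; this gives a new state. If $B\cap T\neq\emptyset$, we agree that $P(K\cup B,\iota)=\Phi(K\cup B,\iota)=1$. We claim that
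\begin{equation}\label{EqClose}
\EE\big[\Phi(K\cup B,\iota)\big]\leq\PP\big(B_0\cup Y_\iota\lr T\text{ in }\tL^U\big).
\end{equation}
If $B$ meets $T$, the event on the right occurs. Otherwise, condition on $B$. Its value is determined by the loops that visit $B$ and at least two vertices. So $\tL^{U\setminus B}$, the marks $Y_\iota$, and the $(x,e)$-loops with $x\in B$ remain independent and keep their laws. The $(x,e)$-loops connect $B_0$ to the midpoint of each edge from $B$ to $U\setminus B$, independently and with probability at least $1-e^{-\delta_1}$. Together with $Y_\iota$, these midpoints dominate the marks of the new state. This proves \eqref{EqClose}.

\emph{Induction.} We prove $P(K,\iota)\leq\Phi(K,\iota)$ by induction on the pair
\[
\Big(|U|,\ \sum_{x\in K}(J-\iota(x))\Big)
\]
in lexicographic order. If $\iota\equiv J$, no available loop visits $K$, and $P(K,\iota)=0$. Otherwise let
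\[
i=\min\iota,\qquad A=\{x\in K:\iota(x)=i\},\qquad\iota'=\iota+1_A.
\]
Reveal the loops of $\cL'$ of class $i$ that lie in $U\cup A$ and visit $A$. These are exactly the loops that are available for $\iota$ but not for $\iota'$. Let $B_0$ be the set of vertices of $U$ that they visit, and let $B$ be its closure as above. Given $B_0$ and $B$, the loops available in $(K\cup B,\iota')$ have their original law. That state comes earlier in our order, whether or not $B$ is empty. By the induction hypothesis and \eqref{EqClose},
\[
P(K,\iota)\leq\EE\big[P(K\cup B,\iota')\big]\leq\EE\big[\Phi(K\cup B,\iota')\big]\leq\PP\big(B_0\cup Y_{\iota'}\lr T\text{ in }\tL^U\big).
\]

Take $F,N,M$ as in Proposition \ref{PropKey}, with $n=2^i$ and the rates of $Y_\iota$. These rates are at most $\delta_i=\eta n^{-\beta}$, because $i$ is the minimum of $\iota$. Then $\Phi(K,\iota)=1-\EE[F]$. By conditioning on $W$, the last probability in the display equals
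\[
1-\EE\Big[Fe^{(\delta_i-\delta_{i+1})N-\varepsilon M}\Big]\leq1-\EE[F]-(\delta_i-\delta_{i+1})\EE[FN]+\varepsilon\EE[FM].
\]
Since $\delta_i-\delta_{i+1}=\varepsilon C_1n^{-\beta}$, Proposition \ref{PropKey} bounds this by $1-\EE[F]$. The induction is complete.

Finally, take $K=\emptyset$ and $B_0=S$. The probability that $S\lr T$ in $\cL\cup\cL'$ is $\EE[P(B,1)]\leq\EE[\Phi(B,1)]$. By \eqref{EqClose} this is at most $\PP(S\lr T\text{ in }\tL^\Lambda)$. The bound on the two-point function follows from \eqref{EqArcsin}.
\end{proof}

\section{Consequences for loop percolation}\label{SecPerco}

To pass to Brownian loops, we need to know that two random walks on $\ZZ^3$ which come close to each other are likely to intersect. Estimates of this kind go back to Lawler \cite{Lawler}. We include the argument in the form we need. Balls are Euclidean in this section.

\begin{lemma}\label{LemIntersect}
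Fix $M\geq1$. Let $X,X'$ be independent simple random walks on $\ZZ^3$, and $j,j'\in[N^2/M,MN^2]$. The probability of the event
\[
\dist\big(X[0,j/2],X'[0,j'/2]\big)\leq\delta N,\qquad X[0,2j/3]\cap X'[0,2j'/3]=\emptyset
\]
tends to $0$ as $N\to\infty$ and then $\delta\to0$, uniformly in $j,j'$ and in the starting points.
\end{lemma}

\begin{proof}
Let $k=\lfloor\frac12\log_4(1/\delta)\rfloor$ and $r_i=4^i\delta N$. Let $z\in\delta N\ZZ^3$ be such that $X[0,j/2]$ visits $B(z,2\delta N)$. The mean number of such $z$ is $O(\delta^{-3})$. After the first such visit, consider for $1\leq i\leq k$ the piece of $X$ between its first exits from $B(z,r_i)$ and from $B(z,2r_i)$. Call it good if its capacity is at least $c_0r_i$.

For any $p>0$ we can choose $c_0$ so that each piece, given the past, is good with probability at least $1-p$. Indeed, for small $a$ the piece is likely to last $ar_i^2$ steps, and the normalized occupation measure of these steps has mean Green energy $O(a^{-1/2}r_i^{-1})$. Choose $p$ so that $2^kp^{k/2}=o(\delta^3)$. Then, with probability tending to $1$, at least half of the pieces are good for every $z$ as above.

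Condition on such an $X$. When $X'$ first comes within distance $\delta N$ of $X[0,j/2]$, choose a grid point $z$ within distance $\delta N$ of its position. If the $i$-th piece is good, then $X'$ hits it between its next exits from $B(z,r_i)$ and $B(z,r_{i+1})$ with conditional probability at least some $c_1>0$. So $X'$ misses all the pieces with probability at most $(1-c_1)^{k/2}$.

All this takes place within distance $5\sqrt\delta N$ of $z$. With probability tending to $1$, neither walk stays in a ball of that radius for $N^2/(6M)$ consecutive steps before time $MN^2$. The intersection then occurs before the times $2j/3$ and $2j'/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPerco}]
The clusters of $\tL$ are almost surely bounded. This is Proposition 5.5 of \cite{Lupu} on $\ZZ^d$, and is proved in \cite{DPR} for all transient vertex-transitive graphs. Apply Theorem \ref{ThmCompare} with $S=\{o\}$ and $T$ the complement of a large ball. The first assertion follows.

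Now let $\cG=\ZZ^3$ and $\alpha=\frac12+\varepsilon$. By Theorem 1.2 of \cite{CDarm}, the probability that a sign cluster on the metric graph joins $B(0,N)$ to $B(0,RN)^c$ is at most $CR^{-1/2}$, for all $N\geq1$ and $R\geq2$. By Theorem \ref{ThmCompare}, the same bound holds for the clusters of $\cL_\alpha$.

Fix $M$, and keep the loops of $\cL_\alpha$ with root in $B(0,MN)$ and length in $[N^2/M,MN^2]$. Rescaled by $N$, they converge in law, for the uniform topology, to a finite Poisson family of Brownian loops (see \cite{SS}). As $M\to\infty$ these families increase to the Brownian loop soup of intensity $\alpha$.

The first two thirds of a random walk bridge have a bounded density with respect to the free walk, and the bridge is reversible. So Lemma \ref{LemIntersect} and the Mecke formula show that the mean number of pairs of kept loops which are disjoint but within distance $\delta N$ tends to $0$, as $N\to\infty$ and then $\delta\to0$. Hence, in a Skorokhod coupling, any two intersecting Brownian loops of the family correspond to intersecting discrete loops with probability tending to $1$.

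Letting $M\to\infty$, we find that a finite chain of Brownian loops joins $B(0,\frac12)$ to $B(0,2R)^c$ with probability at most $CR^{-1/2}$. Let $R\to\infty$ and use translation invariance.
\end{proof}

\section{The vacant set and the level sets of the free field}\label{SecLevel}

Fix $h\in(0,H]$. Constants may now depend on $\cG$ and $H$. We define an enhanced level set with three parameters $K\geq2$, $t\in[h-\frac12,h]$ and $s\in[0,\frac12]$. Let $(\xi_x)_{x\in V}$ be i.i.d.\ Bernoulli variables of parameter $s$, independent of $(\phi_x)_{x\in V}$, and let
\[
E_x=\{\phi_x>h-1\}\cap\{\phi_y>h-K\text{ for all }y\sim x\}.
\]
A vertex $x$ is \emph{open} if $\phi_x>t$, or if $\xi_x=1$ and $E_x$ occurs. The set of open vertices is non-decreasing in $\phi$. For $s=0$ it is $\{\phi>t\}$.

\begin{lemma}\label{LemCoupling}
For $t=h$ and $s=s_0:=(e^{-2K}/2)^\Delta$, there is a coupling in which every open vertex belongs to $\mathcal V^{h^2/2}$.
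\end{lemma}

\begin{proof}
Call an edge \emph{cut} if the metric graph field is at least $h$ somewhere on it, endpoints included. The field can be coupled with the interlacement of level $h^2/2$ so that no trajectory crosses a cut edge. On $\ZZ^d$ this is the coupling built in the proof of Theorem 3 of \cite{Lupu}. For transient vertex-transitive graphs it follows from the isomorphism theorem of \cite{DPR}.

Given the field on $V$, the edges $\{x,y\}$ are cut independently, with probabilities
\[
\exp\big(-2(h-\phi_x)_+(h-\phi_y)_+\big).
\]
On $E_x$ this is at least $e^{-2K}$ for each edge at $x$. Give the half-edges i.i.d.\ Bernoulli labels of parameter $e^{-2K}/2$, independent of the field on $V$. We can arrange that any edge whose probability of being cut is at least $e^{-2K}$ is cut as soon as one of its halves has label $1$. Let $\xi_x$ be the product of the labels at $x$. Then all the edges at an open vertex are cut, so this vertex is vacant.
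\end{proof}

Fix $R\geq1$ and a finite set $\Lambda\supseteq B(o,R+2)$. Until further notice, $\phi$ is the free field that vanishes outside $\Lambda$. Let $\mathcal A$ be the event that an open path joins $o$ to the sphere $\{x:\dist(o,x)=R\}$.

For $x\in B(o,R)$, let $\cP_x$ be the event that $x$ is pivotal: $\mathcal A$ holds if $x$ is declared open and fails if $x$ is declared closed, the other vertices keeping their states. This event does not depend on $\xi_x$, nor on the value of $\phi_x$ in $(h-K,\infty)$. Let $\PP^x=\PP(\,\cdot\mid\phi_x=t)$. In the next two lemmas we assume $\PP^x(\cP_x)>0$. It is essential that their constants do not depend on $K$, $s$, $R$ or $\Lambda$.

\begin{lemma}\label{LemLower}
For all $y\in\Lambda$, $\EE^x\big[(t-\phi_y)_+\mid\cP_x\big]\leq C$.
\end{lemma}

\begin{proof}
We condition further on the open cluster $\Gamma$ of $o$ when $x$ is declared closed; it is empty if $x=o$. Let $\Pi$ be the set of vertices outside $\Gamma\cup\{x\}$ that have a neighbour in $\Gamma$. The conditioning says that $\Gamma$ is open, that $\Pi$ is closed, and that $x$ is joined to the sphere by a path whose other vertices are open and outside $\Gamma\cup\Pi$. After averaging over $\xi$, the conditional law of $\phi$ has a density with respect to $\PP^x$ proportional to
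\begin{equation}\label{EqDensity}
g(\phi)\prod_{v\in\Pi}1_{\phi_v\leq t}\,(1-s1_{E_v}),
\end{equation}
with $g$ non-decreasing. Let $u(z)$ be the mean of $(t-\phi_z)_+$ under this law, and $\bar u=\max_\Lambda u<\infty$. Then $u(x)=0$, and $u\leq1$ on $\Gamma$.

Let $\Pi'$ be the set of vertices other than $x$ within distance $1$ of $\Pi$. Take $z\in\Pi'$, condition on the field off $z$, and let $b$ be its average over the neighbours of $z$. We have
\[
(t-\phi_z)_+\leq(t-b)_++(t\wedge b-\phi_z)_+.
\]
At most $\Delta+1$ of the factors $1-s1_{E_v}$ depend on $\phi_z$, and each lies in $[\frac12,1]$. Without them, the law of $\phi_z$ would dominate a Gaussian of mean $b$ and variance $1/\Delta$ conditioned to be at most $t$. Under the latter law, $(t\wedge b-\phi_z)_+$ has mean at most $1$, whatever $b$ is. Therefore
\[
u(z)\leq2^{\Delta+1}+\frac1\Delta\sum_{z'\sim z}u(z'),\qquad z\in\Pi'.
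\]
Every vertex of $\Pi$ has a neighbour in $\Gamma$, so $u\leq C+(1-\Delta^{-1})\bar u$ on $\Pi$. Applying the inequality once more gives $u\leq C+(1-\Delta^{-2})\bar u$ on $\Pi'$.

Given the field on $\Pi'$, the weight \eqref{EqDensity} is non-decreasing in the remaining coordinates. By the Gaussian FKG inequality (\cite{Pitt}), the field there dominates the sum of a zero-boundary free field and the harmonic extension of its values on $\Pi'\cup\{x\}\cup\Lambda^c$. Hence $u\leq\max_{\Pi'\cup\{x\}}u+|t|+C$ on $\Lambda$. Altogether $\bar u\leq C+(1-\Delta^{-2})\bar u$, and so $\bar u\leq C$.
\end{proof}

The upper tail needs another argument, because the open paths push the field upwards. We use the fact that a connection through $y$ needs only boundedly many of the excursions that make up the occupation time at $y$.

\begin{lemma}\label{LemUpper}
For all $y\sim x$, $\EE^x\big[(\phi_y-t)_+\mid\cP_x\big]\leq C$.
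\end{lemma}

\begin{proof}
We recall the isomorphism with boundary values (\cite{ALS}, Propositions 2.4 and 2.5). On a finite metric graph with boundary values $b\geq0$, take a loop soup of parameter $\frac12$ and an independent Poisson process of boundary excursions of intensity $\frac12\sum_{v,v'}b(v)b(v')\mathbf n_{v,v'}$. Here $\mathbf n_{v,v'}$ is the measure on excursions from $v$ to $v'$, which does not depend on $b$. Give the sign $+$ to the clusters that contain an excursion, and independent uniform signs to the others. Then the signed square root of twice the occupation field is the free field with boundary values $b$, and the clusters are its sign clusters. We regard each edge leaving $\Lambda$ as ending at a boundary point of its own.

Under $\PP^x$, the field $\psi=\phi-t$ has boundary values $0$ at $x$ and $-t$ outside $\Lambda$. Let $\hat\psi$ be the field with boundary values $0$ and $|t|$ instead. If $t\leq0$, take $\psi=\hat\psi$ and let $\mathcal N$ be the sure event. If $t>0$, the isomorphism shows that $\psi$ can be obtained from $\hat\psi$ by changing the sign of the clusters that reach $\Lambda^c$. In that case let $\mathcal N$ be the event that the cluster of $y$ does not reach $\Lambda^c$. In both cases, for $a>0$,
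\[
\PP^x(\cP_x,\ \psi_y\in da)=\rho(a)\pi(a)\,da,\qquad\pi(a)=\PP^x(\cP_x\cap\mathcal N\mid\hat\psi_y=a),
\]
where $\rho$ is the density of $\hat\psi_y$. It is Gaussian, with mean in $[0,|t|]$ and variance in $[1/\Delta,C]$. We claim that
\begin{equation}\label{EqThin}
\pi(a')\geq(a'/a)^{4\Delta+4}\,\pi(a),\qquad0<a'\leq a.
\end{equation}
Integrating \eqref{EqThin} against $\rho(a')$ over $a'\in[\frac12,1]$ gives $\pi(a)\leq Ca^{4\Delta+4}\PP^x(\cP_x)$ for $a\geq1$, and the lemma follows.

To prove \eqref{EqThin}, represent $\hat\psi$ given $\hat\psi_y=a$ by loops and excursions, with $y$ as an additional boundary point of value $a$. Keep each excursion with $j$ endpoints at $y$ with probability $(a'/a)^j$, independently. Give fresh signs to the newly created clusters that contain no excursion, and leave $\xi$ unchanged. The result represents $\hat\psi$ given $\hat\psi_y=a'$.

Suppose that $\cP_x\cap\mathcal N$ holds before this thinning, and let $\cC$ be the set of vertices in the cluster of $y$ at that stage. The thinning preserves $\mathcal N$, does not change $\psi$ at vertices outside $\cC$, and does not increase it on $\cC$. So $\mathcal A$ still fails when $x$ is declared closed. Moreover, each vertex of $\cC$ is linked to $y$ by a chain of loops and excursions in which at most one member has an endpoint at $y$. Keeping that member keeps the vertex in the cluster of $y$.

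Choose a self-avoiding path in $B(o,R)$ from $o$ to the sphere, all of whose vertices other than $x$ are open. Removing $x$ leaves two arms, possibly empty, which we orient towards $x$. An arm that stays at distance at least $2$ from $\cC$ remains open. For any other arm, let $v$ be its first vertex within distance $1$ of $\cC$. Suppose that all vertices of $\cC\cap B(v,1)$ remain in the cluster of $y$. The field $\phi$ then stays above $t>h-K$ at these vertices, so the arm remains open up to and including $v$. From $v$ it can be continued to $y$ inside the new cluster of $y$, whose vertices are open.

Thus $\cP_x$ is preserved if at most $2(\Delta+1)$ specified excursions are kept. Each is kept with probability at least $(a'/a)^2$, which proves \eqref{EqThin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLevel}]
By Lemmas \ref{LemLower} and \ref{LemUpper} and Markov's inequality, there is $K_0\geq1$, not depending on $K$, such that the event $\mathcal M_x=\{|\phi_y-t|\leq K_0\text{ for all }y\sim x\}$ satisfies
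\[
\PP^x(\cP_x\cap\mathcal M_x)\geq\tfrac12\PP^x(\cP_x).
\]
Fix $K=K_0+1$, and let $\theta(t,s)=\PP(\mathcal A)$. This is a polynomial in $s$ whose coefficients are finite combinations of Gaussian measures of boxes, so it is continuously differentiable. With $\rho_x$ the density of $\phi_x$, differentiation gives
\[
-\partial_t\theta\leq\sum_x\rho_x(t)\,\PP^x(\cP_x),\qquad
\partial_s\theta=\sum_x\PP\big(\cP_x\cap E_x\cap\{\phi_x\leq t\}\big).
\]
On $\mathcal M_x$, replace the value $\phi_x=t$ by any value in $(t-\frac12,t]$. This changes the joint Gaussian density by a bounded factor, does not affect $\cP_x$, and leaves the field in $E_x$. Hence
\[
\PP\big(\cP_x\cap E_x\cap\{\phi_x\leq t\}\big)\geq c\,\rho_x(t)\,\PP^x(\cP_x\cap\mathcal M_x),
\]
and therefore $-\partial_t\theta\leq C_2\,\partial_s\theta$.

Put $c=\min(\frac12,s_0/C_2)$. Then $\theta$ is non-decreasing along the segment from $(h-c,0)$ to $(h,s_0)$, so $\theta(h-c,0)\leq\theta(h,s_0)$. The constant $c$ does not depend on $\Lambda$ or $R$. Let $\Lambda\uparrow V$, apply Lemma \ref{LemCoupling}, and let $R\to\infty$. This proves the inequality of the theorem.

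It remains to deduce the statements on critical parameters. In the coupling recalled in the proof of Lemma \ref{LemCoupling}, the set $\{\phi<h\}$ contains infinite trajectories for every $h>0$. By symmetry, $h_*\geq0$. If $h_*<\infty$, take $H=h_*+1$ and $h=h_*+c/2$. Then $\{\phi>h-c\}$ percolates, and so does $\mathcal V^{h^2/2}$. Thus
\[
\sqrt{2u_*}\geq h_*+c/2>h_*\geq0.
\]
If $h_*=\infty$, the same inequality gives $u_*=\infty$.
\end{proof}

\end{document}
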